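\documentclass[12pt]{article}

\usepackage[english]{babel}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}

\begin{document}
\title{Chromatic index of designs and orthogonal arrays with block size less than twice the strength}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a $k$-graph $H$, the chromatic index $\chi'(H)$ is the least number of matchings that partition the edges of $H$. Kelly conjectured that, for fixed $t$ and $k$, every Steiner system $S(t,k,n)$ of degree $D$ has chromatic index $(1+O(1/n))D$, and that the same is true for partite Steiner systems. The known general bounds come from the nibble method, and their relative error is never below $n^{-1/2}$. In this paper, we prove both conjectures for all $3\le t<k<2t$. The result holds for designs and orthogonal arrays of every index, and the order of the error term cannot be improved. In particular, every Latin hypercube of order $n$ and dimension $t\ge3$ can be partitioned into $n^{t-1}+O(n^{t-2})$ partial transversals.
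\end{abstract}

\section{Introduction}
A {\it $k$-graph} $H$ on a vertex set $V$ is a family of $k$-element subsets of $V$, called {\it edges}, and $|H|$ is the number of edges. A {\it matching} is a set of pairwise disjoint edges. The {\it chromatic index} $\chi'(H)$ is the least number of matchings that partition $H$. If $\Delta(H)$ is the maximum degree, then $\Delta(H)\le\chi'(H)\le k\Delta(H)$, where the upper bound comes from greedy colouring.

A {\it $t$-$(n,k,\lambda)$ design} is a $k$-graph on $n$ vertices in which any $t$ vertices lie in exactly $\lambda$ edges. For $\lambda=1$ it is a {\it Steiner system} $S(t,k,n)$. A {\it partite $t$-$(n,k,\lambda)$ design} has $k$ disjoint vertex classes $V_1,\ldots,V_k$ of size $n$, every edge has one vertex in each class, and any $t$ vertices from different classes lie in exactly $\lambda$ edges. This is an orthogonal array of strength $t$ and index $\lambda$ without repeated rows. For $\lambda=1$ it is a {\it partite Steiner system}, or an MDS code. If also $k=t+1$, it is a Latin hypercube of dimension $t$, whose matchings are the partial transversals. The two kinds of design are regular, of degree
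$$D=\lambda\binom{n-1}{t-1}\Big/\binom{k-1}{t-1}\qquad\mbox{and}\qquad D=\lambda n^{t-1},$$
respectively. We study how far the chromatic index of a design can be from $D$.

Complete $k$-graphs were settled by Baranyai~\cite{Bar}. For Steiner triple systems, Meszka, Nedela and Rosa~\cite{MNR} conjectured a bound of the form $D+O(1)$. Even the existence of one colour class of the required size is a difficult problem. Keevash, Pokrovskiy, Sudakov and Yepremyan~\cite{KPSY} found matchings missing $O(\log n/\log\log n)$ vertices in Steiner triple systems and Latin squares, and Montgomery~\cite{Mon} reduced this to the best possible constant for large $n$.

For general fixed $2\le t<k$, the theorem of Pippenger and Spencer~\cite{PS} gives $\chi'(H)=(1+o(1))D$ for Steiner systems. Molloy and Reed~\cite{MR} obtained the relative error $n^{-1/k+o(1)}$, and Kang, K\"uhn, Methuku and Osthus improved the exponent.

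\begin{thm}[see Corollary 1.6 in \cite{KKMO}]
For all $2\le t<k$ there is $\eta>0$ such that every $S(t,k,n)$ with $n$ sufficiently large has chromatic index at most $(1+n^{-1/k-\eta})D$.
\end{thm}

Gould and Kelly~\cite{GK} gave a further improvement for $t\ge3$, in both the ordinary and the partite setting. Their relative error is at least $n^{-1/2}$, a barrier which they identify for the nibble method. Kelly conjectured that the truth is much smaller.

\begin{conj}[Kelly, see \cite{GK}]\label{conj}
Let $2\le t<k$ be fixed. Every $S(t,k,n)$ has chromatic index at most $\binom{n+O(1)}{t-1}/\binom{k-1}{t-1}$, and every partite Steiner system with these parameters has chromatic index at most $(n+O(1))^{t-1}$.
\end{conj}

Both bounds say that $\chi'(H)\le(1+O(1/n))D$. In this paper we prove them whenever $3\le t<k<2t$. Our main results are the following two theorems, in which $\lambda\geq1$ may depend on $n$.

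\begin{thm}\label{main}
For all integers $3\le t<k<2t$ there is a constant $C$ such that every $t$-$(n,k,\lambda)$ design $H$ of degree $D$ satisfies $\chi'(H)\le(1+C/n)D$.
\end{thm}

\begin{thm}\label{mainP}
For all integers $3\le t<k<2t$ there is a constant $C$ such that every partite $t$-$(n,k,\lambda)$ design $H$ satisfies $\chi'(H)\le\lambda(n^{t-1}+Cn^{t-2})$.
\end{thm}

The next proposition shows that the error terms have the correct order.

\begin{prop}\label{lower}
For all $2\le t<k$ there are infinitely many $n$ for which some $S(t,k,n)$ has chromatic index at least $(1+(t-1)/n)D$. If $t$ and $n$ are even, then some Latin hypercube of dimension $t$ and order $n$ has chromatic index at least $n^{t-1}+n^{t-2}$.
\end{prop}

We do not treat the cases $(t,k)=(2,3)$ and $k\ge2t$ of Conjecture~\ref{conj}. We also make no attempt to optimise $C$, so our results do not decide which designs have perfect matchings.

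We end this section with some notation. For a $k$-graph $G$ and a vertex set $S$, let $d_G(S)$ be the number of edges containing $S$, and let $\Delta_i(G)$ be its maximum over sets of size $i$. We write $d_G(uv)$ for $d_G(\{u,v\})$, so that $d_G(uu)=d_G(u)$. The {\it link} of $v$ in $G$ is $\{e\setminus\{v\}:v\in e\in G\}$. The subgraph induced by $S$ is $G[S]$, and $V(M)$ is the set of vertices covered by a matching $M$. For a non-partite design we put $V_1=\cdots=V_k=V$. We identify vertices and vertex sets with their indicator vectors. A vector is {\it balanced} if its sums over $V_1,\ldots,V_k$ are equal. Thus edges are balanced, and in the non-partite case every vector is balanced. Implied constants depend only on $k$, and logarithms are natural unless a base is shown.

\section{Lemmas and proofs of main results}

\begin{proof}[Proof of Proposition~\ref{lower}]
Let $n\equiv t-1\pmod{k!}$ be large. For $0\le i<t$, the number
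$$\binom{n-i}{t-i}\Big/\binom{k-i}{t-i}=\frac{(n-i)\cdots(n-t+1)}{(k-i)\cdots(k-t+1)}$$
is an integer. Keevash~\cite{Kee} proved that these conditions imply the existence of an $S(t,k,n)$ for large $n$. Such a system has $nD/k$ edges and its matchings have at most $(n-t+1)/k$ edges, which gives the first statement.

For the second, let the edges be the solutions of $x_1+\cdots+x_{t+1}=0$ in $\mathbb Z_n$. The sum of all vertices is $(t+1)n(n-1)/2\not\equiv0\pmod n$. So there is no perfect matching, and $\chi'\ge n^t/(n-1)$.
\end{proof}

We prove Theorems~\ref{main} and~\ref{mainP} together. From now on, $3\le t<k<2t$ and $H$ is a design of either kind, with vertex set $V$ and degree $D$. Since $\chi'(H)\le kD$, we may assume throughout that $n$ is sufficiently large in terms of $k$. We have $|H|\le n^k$, and $t\ge3$ gives
\begin{equation}\label{codeg}
\Delta_2(H)\le kD/n,\qquad 1\le\Delta_3(H)\le k^2D/n^2.
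\end{equation}
Set
$$s=20k^2,\qquad\gamma=1/s,\qquad p=n^{-4\gamma},\qquad\zeta=n^{-5k\gamma}=n^{-1/(4k)}.$$

The proof uses the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}. First we set aside one absorber for every future colour. Then we colour in $s$ rounds, each of which reduces the uncoloured degree by a factor of about $n^{\gamma}$. In a round, a covering lemma supplies many matchings, and the absorbers extend each of them until it misses only $O(1)$ vertices. Unused absorber edges are passed to the next round. This scheme is a form of iterative absorption, see~\cite{GKLO}, and see~\cite{CGL} for its use in factorising dense hypergraphs.

\begin{lem}[Absorption lemma]\label{absorption}
There are constants $\epsilon,c,C_0>0$, depending only on $k$, with the following property. Let $H'\subseteq H$ with $|H\setminus H'|\le\epsilon|H|$. For each $v\in V$, let $L_v$ be a nonempty $(k-1)$-graph on $V$ with $\Delta(L_v)\le4k|L_v|/n$. Then there are $A\subseteq H'$ and balanced sets $U\subseteq Q$, where $Q$ is the union of the edges of $A$, such that:
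\begin{itemize}
\item[(A1)] $|A|\le n^{1-3\gamma}$, $\Delta(A)\le\log^6n$ and $|U|\le3kpn$;
\item[(A2)] $|L_v[U]|\ge p^{k-1}|L_v|/4$ for every $v\in V$;
\item[(A3)] for every balanced $W\subseteq U$ with $|W|\le cpn$, there is a random set $Y\subseteq U\setminus W$ such that $\mathbb P(v\in Y)\le C_0/(pn)$ for all $v$, and $A$ always contains a matching with vertex set $Q\setminus(W\cup Y)$.
\end{itemize}
\end{lem}

We call $(A,Q,U)$ an {\it absorber} and $U$ its {\it pool}. A subgraph $G\subseteq H$ is {\it $d$-smooth} if $\Delta_2(G)\le3kd/n$ and
$$\sum_{v\in V}\Big|d_G(uv)-\frac dD\,d_H(uv)\Big|\le\frac d{10}\qquad\mbox{for every }u\in V.$$

\begin{lem}[Covering lemma]\label{covering}
Let $n\le d\le2D$ and $n^{-2\gamma}\le\theta\le n^{-\gamma/2}$. Suppose that $G\subseteq H$ and the sets $U_j\subseteq Q_j\subseteq V$, $1\le j\le d$, satisfy:
\begin{itemize}
\item[(C1)] $G$ is $d$-smooth and all its degrees are $(1\pm\theta)d$;
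\item[(C2)] each $Q_j$ is balanced, $|Q_j|\le\theta n$, and each vertex lies in at most $\theta d$ of the $Q_j$;
\item[(C3)] for all $v$ and $j$, at least $n^{-4k\gamma}d$ edges $e\in G$ satisfy $v\in e\subseteq U_j\cup\{v\}$.
\end{itemize}
Then for some $m\le d$ there are edge-disjoint matchings $M_1,\ldots,M_m$ in $G$ with $V(M_j)=(V\setminus Q_j)\cup W_j$, where $W_j\subseteq U_j$ and $|W_j|\le k\zeta n$. Moreover, $G'=G\setminus\bigcup_jM_j$ satisfies
$$\Delta(G')=O(\theta d),\qquad\Delta_2(G')=O(\theta d/n+n^{\gamma/4}).$$
\end{lem}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{mainP}]
I. {\it Layers.} Put $\rho_i=n^{-\gamma i}$ for $1\le i<s$, $\rho_0=1-\sum_{i=1}^{s-1}\rho_i$ and $d_i=\rho_iD$. By (\ref{codeg}),
\begin{equation}\label{di}
d_i\ge n^{\gamma}D/n\ge n^{1+\gamma}/k^2\qquad(0\le i<s).
\end{equation}
Partition $H$ into $H_0,\ldots,H_{s-1}$ by putting each edge in $H_i$ with probability $\rho_i$, independently. Form $P_0$ by keeping each edge of $H_0$ independently with probability $n^{-\gamma}$, and let $P_i=H_i$ for $i\ge1$. Every pair of distinct vertices has degree $0$ or at least $D/n$ in $H$. So by (\ref{di}) and Chernoff's bound we can fix an outcome in which
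\begin{equation}\label{layers}
d_{H_i}(v)=(1\pm n^{-1/3})d_i,\qquad d_{H_i}(uv)=(1\pm n^{-\gamma/3})\rho_id_H(uv)
\end{equation}
for all $i,u,v$, and in which the corresponding estimates hold for $P_0$. In particular, for each $i$ the links of $P_i$ satisfy the hypothesis on the $L_v$ in Lemma~\ref{absorption}, and each has at least $n^{-\gamma}d_i/2$ edges.

\medskip
II. {\it Absorbers.} For $0\le i<s$ and $1\le j\le2d_i$, we choose absorbers $(A_{i,j},Q_{i,j},U_{i,j})$ one at a time. They will be pairwise edge-disjoint and lie in $H_0\setminus P_0$.

Let $K$ be a large constant, and consider the absorbers already chosen with first index $i$. Call a vertex {\it heavy} if it lies in at least $Kn^{-3\gamma}d_i$ of their edges or in at least $Kpd_i$ of their pools. Call a pair {\it heavy} if it lies in at least $Kn^{-3\gamma}d_i/n$ of their edges. By (A1), there are $O(n/K)$ heavy vertices and $O(n^2/K)$ heavy pairs. By (\ref{codeg}), only $O(|H|/K)$ edges contain one of them. Delete these edges from $H_0\setminus P_0$, together with the $o(|H|)$ edges of all earlier absorbers. For $K$ large, the resulting $H'$ has $|H\setminus H'|\le\epsilon|H|$. The next absorber is given by Lemma~\ref{absorption}, applied to $H'$ and the links of $P_i$.

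Let $A_i=\bigcup_jA_{i,j}$. A heavy vertex or pair is not used again with the same $i$, so
\begin{equation}\label{loads}
\Delta(A_i)=O(n^{-3\gamma}d_i),\qquad\Delta_2(A_i)=O(n^{-3\gamma}d_i/n+\log^6n).
\end{equation}
For fixed $i$, each vertex lies in $O(pd_i)$ pools $U_{i,j}$ and in at most $\Delta(A_i)$ sets $Q_{i,j}$.

\medskip
III. {\it Rounds.} For $0\le i\le s$, let
$$T_i=(H_0\cup\cdots\cup H_{i-1})\setminus(A_i\cup\cdots\cup A_{s-1}),$$
so that $T_0=\emptyset$ and $T_s=H$. We construct families $\mathcal M_i$ of edge-disjoint matchings in $T_i$ with the following properties, where $E_i$ is the set of edges of $T_i$ not used by $\mathcal M_i$.
\begin{itemize}
\item[(i)] Every vertex is missed by $O(D/n)$ members of $\mathcal M_i$.
\item[(ii)] If $i<s$, then $\Delta(E_i)=o(d_i)$ and $\Delta_2(E_i)=o(d_i/n)$. Also $\Delta(E_s)=O(D/n)$.
\end{itemize}
The implied constants may grow with $i$, which is harmless since $s$ depends only on $k$.

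Take $\mathcal M_0=\emptyset$, and suppose that $\mathcal M_i$ has been found for some $i<s$. Let $G=H_0\setminus(A_0\cup\cdots\cup A_{s-1})$ if $i=0$, and $G=H_i\cup E_i$ otherwise. Then $H$ is the disjoint union of $G$, the members of $\mathcal M_i$, the $H_l$ with $l>i$, and the $A_l$ with $l\ge i$. Put $d=D-|\mathcal M_i|-\sum_{l>i}d_l$. By (i), (\ref{layers}) and (\ref{loads}),
$$d_G(v)=d+O(n^{-2\gamma}d_i+D/n)\qquad\mbox{for all }v.$$
The symmetric difference of $G$ and $H_i$ has maximum degree $o(d_i)$, so $d=(1+o(1))d_i$. Together with (\ref{layers}) and (ii), this also shows that $G$ is $d$-smooth. Hence (C1) holds with
$$\theta=K'\Big(n^{-2\gamma}+\frac D{nd_i}\Big)$$
for some constant $K'\ge1$. Note that $\theta=O(n^{-2\gamma})$ if $i\le s-2$, and $\theta=O(n^{-\gamma})$ if $i=s-1$. The sets $Q_{i,j}$ satisfy (C2) by part II. Since $P_i\subseteq G$, the sets $U_{i,j}$ satisfy (C3) by (A2), as $p^{k-1}n^{-\gamma}d_i/8\ge n^{-4k\gamma}d$.

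Let $M_j$, $W_j$ and $G'$ be given by Lemma~\ref{covering}. Each $W_j$ is balanced, because $V$, $Q_{i,j}$ and $V(M_j)$ are. Also $|W_j|\le k\zeta n\le cpn$. Apply (A3) independently for each $j$. It extends $M_j$, using edges of $A_{i,j}$, to a matching with vertex set $V\setminus Y_j$. For every vertex $v$, the expected number of $j$ with $v\in Y_j$ is at most $O(pd_i)\cdot C_0/(pn)=O(D/n)$. Since $D/n\ge n/k^2$, Chernoff's bound gives an outcome in which all these numbers are $O(D/n)$. Add the extended matchings to $\mathcal M_i$ to form $\mathcal M_{i+1}$. Then (i) holds. Moreover $E_{i+1}\subseteq G'\cup A_i$, so
$$\Delta(E_{i+1})=O(\theta d_i),\qquad\Delta_2(E_{i+1})=O(\theta d_i/n+n^{\gamma/4}).$$
For $i\le s-2$, (ii) follows from $d_{i+1}\ge n^{-\gamma}d_i$ and (\ref{di}). For $i=s-1$, it follows from $n^{-\gamma}d_{s-1}=D/n$.

A fixed vertex is covered by at most $D$ members of $\mathcal M_s$, so $|\mathcal M_s|\le D+O(D/n)$ by (i). Colouring $E_s$ greedily takes $O(D/n)$ further colours. This proves both theorems.
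\end{proof}

It remains to prove the two lemmas. Lemma~\ref{absorption} is proved in Section 3, and Lemma~\ref{covering} in Section 4.

\section{Absorption lemma}
We first solve the absorption problem with signed sums of edges, and then turn signed sums into matchings. This follows the use of integral solutions by Keevash~\cite{Kee}, and of edge lattices by Keevash and Mycroft~\cite{KM} and Han~\cite{Han}. We need two standard results.

\begin{lem}[Sinclair and Jerrum~\cite{SJ}]\label{mixing}
Let $P$ be a symmetric stochastic matrix indexed by a finite set $W$, with all diagonal entries at least $1/2$. Suppose that $\sum_{x\in S,y\notin S}P(x,y)\ge\Phi|S|$ whenever $|S|\le|W|/2$, where $0<\Phi\le1$. Then $|P^l(x,y)-1/|W||\le(1-\Phi^2/2)^l$ for all $x,y,l$.
\end{lem}

\begin{lem}[Bene\v s~\cite{Ben}, see Section 3.2 in \cite{Lei}]\label{network}
For every $h\ge1$ there is an acyclic digraph on $(2h+1)2^h$ nodes, with $2^h$ sources, $2^h$ sinks and all in- and out-degrees at most $2$, in which every bijection from the sources to the sinks is realised by node-disjoint directed paths.
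\end{lem}

An {\it ordered edge} is a tuple $e=(e_1,\ldots,e_k)\in V_1\times\cdots\times V_k$ whose entries form an edge of $H$. Let $\kappa=\lambda$ in the partite case and $\kappa=\lambda(k-t)!$ otherwise. If we prescribe the entries in $i\le t$ positions, then at most $\kappa n^{t-i}$ ordered edges remain. If the prescribed entries are distinct, then $(1-o(1))\kappa n^{t-i}$ remain.

For each $j\in[k]=\{1,\ldots,k\}$, fix $j^*\ne j$ and a partition $[k]\setminus\{j,j^*\}=I\cup J$ with $|I|=t-2$ and $|J|=k-t$. The assumption $k<2t$ enters through the inequality $|J|+1\le t$. Let $\Omega_j=\prod_{i\in I\cup J}V_i$, and for $X\in\Omega_j$ put
$$\sigma(X)=\sum_{i\in I}X_i-\sum_{i\in J}X_i\in\mathbb Z^V.$$
A {\it $j$-switch from $r$ to $r'$} is a pair $(e,f)$ of ordered edges with $e_j=r$, $f_j=r'$ and $e_{j^*}=f_{j^*}$, and with no other common vertex. Its {\it input} is $X=(e_I,f_J)\in\Omega_j$ and its {\it output} is $Y=(f_I,e_J)\in\Omega_j$. As vectors,
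\begin{equation}\label{switch}
e-f=r-r'+\sigma(X)-\sigma(Y).
\end{equation}
The reversed pair $(f,e)$ is a $j$-switch from $r'$ to $r$, with input $Y$ and output $X$. Put $\omega=\kappa^2n^{2t-k-1}$.

\begin{fact}\label{count}
Let $r,r'\in V_j$ be distinct.
\begin{itemize}
\item[(a)] The number of $j$-switches from $r$ to $r'$ lies between $(1-o(1))\omega n^{k-2}$ and $\omega n^{k-2}$. At most $\omega$ of them have a given input, and at most $\omega$ have a given output.
\item[(b)] At most $2k\omega n^{k-3}$ of them contain a given vertex $u\notin\{r,r'\}$.
\item[(c)] Given a set of at most $\xi D$ edges through $r$, at most $\xi\omega n^{k-2}$ of them have $e$ in this set. The same holds for $r'$ and $f$.
\item[(d)] If $u$ is not an entry of $X\in\Omega_j$, then at most $2k\omega n$ $j$-switches, with arbitrary ends, have input $X$ and contain $u$.
\end{itemize}
\end{fact}
\begin{proof}
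Note that $\omega n^{k-2}=\kappa n^{t-1}\cdot\kappa n^{t-2}$. Choose $e$ with $e_j=r$, and then $f$ with its two prescribed entries. Only $O(\kappa n^{t-2})$ choices of $e$ contain $r'$. For any other $e$, only $O(\kappa n^{t-3})$ choices of $f$ meet $e$ twice. This gives the first statement of (a). The same order of choices, together with reversal, gives (b) and (c).

If the input is also given, then $f$ has $k-t+1\le t$ prescribed entries, so there are at most $\kappa n^{2t-k-1}$ choices for it. After that $e$ has $t$ prescribed entries. This gives the bound $\omega$, and outputs are handled by reversal.

For (d), fix the position of $u$. If $u\in f$, there are at most $\kappa n^{2t-k-1}$ choices for $f$ and then $\kappa n$ for $e$. Otherwise there are at most $\kappa n^{2t-k}$ choices for $f$ and then $\kappa$ for $e$.
\end{proof}

Let $\alpha=1/(100k^3)$. We call $G\subseteq H$ {\it dense} if its set $V^*$ of non-isolated vertices satisfies $|V\setminus V^*|\le\alpha n$, and $d_G(v)\ge(1-\alpha)D$ for all $v\in V^*$. In this case $|H\setminus G|\le2\alpha|H|$. Given $G$, write $x\sim_\ell y$ if $x-y$ is a sum of at most $\ell$ terms $\pm e$ with $e\in G$.

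The next lemma compresses any balanced multiset of vertices to one of bounded size. It plays the role of Montgomery's addition structure~\cite{Mon}. Sparse representations of a similar kind were used for codes by Alrabiah and Guruswami~\cite{AG}.

\begin{lem}\label{short}
Let $G$ be dense, and let $x\in\mathbb Z^{V^*}$ be nonnegative and balanced. Then $x\sim_{O(\|x\|_1)}y$ for some nonnegative $y\in\mathbb Z^{V^*}$ with $\|y\|_1<2k^3$.
\end{lem}
\begin{proof}
Put $m=2k^2$. Suppose first that $x$ is the sum of all entries of $m$ tuples $r^1,\ldots,r^m\in\prod_j(V_j\cap V^*)$. We show that $x\sim_{O(1)}y$ for a nonnegative $y$ with $\|y\|_1<km$. This suffices: a nonnegative balanced vector of norm at least $km$ is coordinatewise at least such a sum, so we can lower its norm repeatedly while keeping it nonnegative and balanced.

For a nonnegative matrix $N$ on $\Omega_j$ with all row and column sums at most $1$, put $\delta(N)=1-|\Omega_j|^{-1}\sum_{X,Y}N(X,Y)$. The identity
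$$\mathbf1-NN'\mathbf1=(\mathbf1-N\mathbf1)+N(\mathbf1-N'\mathbf1)$$
gives $\delta(NN')\le\delta(N)+\delta(N')$ for two such matrices.

Let $\omega N^j_{r,r'}(X,Y)$ be the number of $j$-switches in $G$ from $r$ to $r'$ with input $X$ and output $Y$. By Fact~\ref{count}(a), the row and column sums of $N^j_{r,r'}$ are at most $1$. Let $r\in V_j\cap V^*$. Choosing $e$ and then $f$, we see that $G$ has at least $(1-3\alpha)\kappa^2n^{2t-2}=(1-3\alpha)\omega n|\Omega_j|$ $j$-switches from $r$. Hence the average of $\delta(N^j_{r,r'})$ over $r'\in V_j$ is at most $3\alpha$.

Choose ordered edges $g^1,\ldots,g^m$ of $H$ uniformly at random. The expectation of
$$|\{a:g^a\notin G\}|+\sum_{j=1}^k\sum_{a=1}^m\delta\big(N^j_{r^a_j,g^a_j}\big)$$
is at most $2\alpha m+3\alpha km<1$. Fix a choice for which this quantity is less than $1$. Then every $g^a$ is in $G$, and for each $j$ the product $\prod_aN^j_{r^a_j,g^a_j}$ is nonzero. So $G$ contains $j$-switches from $r^a_j$ to $g^a_j$, for $a=1,\ldots,m$, such that the output of each is the input of the next. Let $X^j$ be the first input and $Y^j$ the last output. Summing (\ref{switch}) over $j$ and $a$ gives
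$$x\sim_{(2k+1)m}\sum_{j=1}^k\big(\sigma(Y^j)-\sigma(X^j)\big).$$
The right side is a sum of $2k(k-2)$ terms $\pm v$ with $v\in V^*$. Replace each term $-v$ by an edge of the link of $v$ in $G$. The resulting vector is nonnegative and has norm at most $2k(k-2)(k-1)<km$.
\end{proof}

Now we turn signed sums into matchings. We do this only for sums of edges from a suitable dense subgraph.

\begin{lem}\label{real}
There is $\epsilon=\epsilon(k)>0$ such that every $H'\subseteq H$ with $|H\setminus H'|\le\epsilon|H|$ has a dense subgraph $G$ with the following property. Suppose that $Z\subseteq F\subseteq V$, $|F|\le n^{1-\gamma}$, and $Z\sim_\ell0$ with $\ell\le\log^3n$. Then $H'$ contains matchings $M^-$ and $M^+$, each with $O(\ell\log^3n)$ edges, such that $V(M^-)\cap F=\emptyset$ and $V(M^+)=V(M^-)\cup Z$.
\end{lem}
\begin{proof}
Fix $i\in[k]$. An {\it $i$-pair} is a pair $(g,g')$ of ordered edges with $g_i=g'_i$ and no other common vertex. The number of $i$-pairs lies between $(1-o(1))\Pi$ and $\Pi$, where $\Pi=\kappa^2n^{2t-1}$. At most $2k\Pi/n$ of them contain a given vertex. For $j\ne i$, at most $\Pi/n^2$ of them have given entries $g_j$ and $g'_j$.

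A {\it move} consists of an $i$-pair $(g,g')$ and, for each $j\ne i$, a $j$-switch $(e^j,f^j)$ from $g_j$ to $g'_j$, with no coincidences among the vertices other than the prescribed ones. The inputs and outputs of its switches form the {\it input} $X$ and {\it output} $Y$ of the move. These lie in $\Omega=\prod_{j\ne i}\Omega_j$, whose elements we call {\it states}. Extend $\sigma$ additively to $\Omega$. By (\ref{switch}),
\begin{equation}\label{move}
\sum_{j\ne i}(e^j-f^j)-g+g'=\sigma(X)-\sigma(Y).
\end{equation}
On the left, each vertex of $X$ or $Y$ occurs once, and every other vertex of the move occurs once with each sign. Reversing the pair and the switches gives a move from $Y$ to $X$.

Put $\Lambda=\Pi\omega^{k-1}$. By Fact~\ref{count}(a), a state $X$ is the input of at most $\Lambda$ moves. Furthermore,
\begin{equation}\label{spread}
\mbox{a vertex }u\notin X\mbox{ lies in }O(\Lambda/n)\mbox{ moves with input }X.
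\end{equation}
Indeed, at most $(2k\Pi/n)\omega^{k-1}$ of these moves have $u\in g\cup g'$. By Fact~\ref{count}(d), at most $2k\omega n\cdot(\Pi/n^2)\cdot\omega^{k-2}$ have $u$ in the $j$-switch.

By Fact~\ref{count}(a) and (b), each $i$-pair extends to between $(1-o(1))\omega^{k-1}|\Omega|$ and $\omega^{k-1}|\Omega|$ moves. At most $\epsilon\kappa n^t$ ordered edges lie outside $H'$. So at most $2\epsilon\Pi$ $i$-pairs, and for each $j$ at most $2\epsilon\Pi$ $j$-switches, use such an edge. A $j$-switch lies in at most $(\Pi/n^2)(\omega n^{k-2})^{k-2}=\omega^{k-1}|\Omega|$ moves. Hence at least $(1-3k\epsilon)\Lambda|\Omega|$ moves lie in $H'$. From now on we consider only these moves.

Put $\phi=\epsilon/\log_2|\Omega|$, and start with the trivial partition of $\Omega$. As long as some part can be split into nonempty sets $S,S'$ with $|S|\le|S'|$ and fewer than $\phi\Lambda|S|$ moves from $S$ to $S'$, split it. A state lies on the smaller side at most $\log_2|\Omega|$ times, so at most $2\epsilon\Lambda|\Omega|$ moves join different final parts. Call the other moves {\it inner}. There are at least $(1-4k\epsilon)\Lambda|\Omega|$ inner moves.

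The following claim uses the random walk argument for rainbow paths of Jiang, Letzter, Methuku and Yepremyan~\cite{JLMY}, which builds on work of Janzer~\cite{Jan}.

\begin{claim}\label{path}
Let $X$ and $Y$ be the input and output of an inner move. Let $F'$ be a set of at most $3n^{1-\gamma}$ vertices, disjoint from $X\cup Y$. Then there is a sequence of $O(\log^3n)$ moves leading from $X$ to $Y$ and avoiding $F'$, in which consecutive moves share only their common state and all other pairs of moves are vertex-disjoint.
\end{claim}

\begin{proof}[Proof of Claim~\ref{path}]
Let $W$ be the part containing $X$ and $Y$. Consider the random walk on $W$ which takes each inner move from the current state with probability $1/(2\Lambda)$, and otherwise stays where it is. Its matrix $P$ satisfies Lemma~\ref{mixing} with $\Phi=\phi/2$. So there is $l_0=O(\log^3n)$ such that all entries of $P^l$ are $(1\pm1/2)/|W|$ for $l\ge l_0$. Take a walk of length $l=3l_0+2$ from $X$, conditioned to end at $Y$.

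Fix steps $a<b$. One of the three stretches before, between and after these steps has length at least $l_0$. Delete that stretch. The probability of any outcome for the remaining steps is at most $3$ times its probability under two independent unconditioned walks, one from $X$ and one run backwards from $Y$. One of these walks may be empty.

Expose the two unconditioned walks step by step. Call a step {\it faulty} if it is a move that has a vertex, outside its input, which lies in $F'\cup X\cup Y$ or in a move exposed earlier. By (\ref{spread}), some step is faulty with probability $O(l(|F'|+l)/n)$. Suppose that none is, and recall that $X\cap Y=\emptyset$. Then steps $a$ and $b$ avoid $F'$. If both are moves, they are either disjoint or consecutive moves sharing only their common state. Summing over $a<b$, the conditioned walk fails to give the required sequence with probability $O(l^3(|F'|+l)/n)=o(1)$.
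\end{proof}

Call an $i$-pair {\it linked} if it extends to at least $\omega^{k-1}|\Omega|/2$ inner moves. At least $(1-9k\epsilon)\Pi$ $i$-pairs are linked. Carry out this construction for every $i$. Say that two edges $g,g'$ are {\it linked at $v$} if, for some $i$, they can be ordered to form a linked $i$-pair with $g_i=v$. This relation is symmetric. It holds for all but a proportion $9k\epsilon$ of the $|V|D^2$ triples $(v,g,g')$ with $v\in g\cap g'$.

A {\it flag} is a pair $(v,g)$ with $v\in g\in H$. It is {\it good} if $g$ is linked at $v$ to at least $2D/3$ edges, and then $g\in H'$. A vertex is {\it nice} if all but at most $D/(10k)$ of its flags are good. An edge is {\it good} if all its vertices are nice and all its flags are good. By Markov's inequality, only $O(\epsilon nD)$ flags are not good and only $O(\epsilon n)$ vertices are not nice. So only $O(\epsilon nD)$ edges are not good.

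Let $S_0$ be the set of vertices lying in more than $\alpha D/2$ edges that are not good. For $\epsilon$ small, $|S_0|\le\alpha n/(2k)$. Let $G$ consist of the good edges avoiding $S_0$. By (\ref{codeg}), each vertex outside $S_0$ has degree at least $(1-\alpha)D$ in $G$. Thus $G$ is dense.

\begin{claim}\label{replace}
Let $g,g'$ be linked at $v$, and let $|F'|\le2n^{1-\gamma}$. Then $g-g'$ is a signed sum of $O(\log^3n)$ edges of $H'$, none containing $v$, such that:
\begin{itemize}
\item[(a)] each $u\in g\setminus\{v\}$ occurs once, in a positive edge, and each $u\in g'\setminus\{v\}$ occurs once, in a negative edge; the resulting flag at $u$ is good if $u$ is nice;
\item[(b)] every other vertex that occurs is outside $F'$ and occurs once with each sign.
\end{itemize}
\end{claim}

\begin{proof}[Proof of Claim~\ref{replace}]
Order $g,g'$ as a linked $i$-pair, and consider its inner moves. By Fact~\ref{count}(b), only $o(\omega^{k-1}|\Omega|)$ of them have a vertex in $F'\setminus(g\cup g')$. By Fact~\ref{count}(c), at most $\omega^{k-1}|\Omega|/5$ of them have a flag $(g_j,e^j)$ or $(g'_j,f^j)$ that is not good although its vertex is nice. Choose an inner move of neither kind, with input $X$ and output $Y$.

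Apply Claim~\ref{path}, forbidding $F'$ and all vertices of this move outside $X\cup Y$. Let $\Sigma$ be the sum of the left sides of (\ref{move}) along the resulting sequence. Its value is $\sigma(X)-\sigma(Y)$. So $\sum_{j\ne i}(e^j-f^j)-\Sigma$ equals $g-g'$, and it has the stated properties.
\end{proof}

Now let $Z$ be a signed sum of at most $\ell$ edges of $G$, and let $V_0\supseteq Z$ be the set of vertices of these edges. All vertices of $V_0$ are nice. We modify the sum, using edges of $H'$ and keeping its value, while maintaining two properties:
\begin{itemize}
\item[(1)] every flag $(u,e)$ with $u\in V_0$ and $e$ in the sum is good;
\item[(2)] every vertex outside $V_0$ lies in at most one negative edge, and in none if it belongs to $F$.
\end{itemize}
Both hold at the start. Suppose that some $v\in V_0$ lies in a negative edge $g'$. Since $Z$ is nonnegative, $v$ also lies in a positive edge $g$. By (1), at least $D/3$ edges are linked at $v$ to both $g$ and $g'$. By (\ref{codeg}), we can choose such an edge $g''$ whose other vertices avoid $F$ and all vertices used so far.

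Write $g-g'=(g-g'')+(g''-g')$. Replace the two brackets in turn using Claim~\ref{replace}, each time forbidding $F$ and all vertices used so far. Properties (1) and (2) are preserved, and the number of occurrences of vertices of $V_0$ in negative edges drops by one.

After at most $k\ell$ such steps, the negative edges form a matching $M^-$ avoiding $F\cup V_0$. The positive edges sum to the indicator vector of $V(M^-)\cup Z$, so they form the required matching $M^+$.
\end{proof}

We can now build the absorber. Its last layer is a template in the sense of Montgomery~\cite{Mon2}. Networks were used for a similar purpose by M\"uyesser and Pokrovskiy~\cite{MP}.

\begin{proof}[Proof of Lemma~\ref{absorption}]
Take $\epsilon$ and $G$ from Lemma~\ref{real}, and let $V^*$ be the set of non-isolated vertices of $G$.

\begin{claim}\label{pool}
There is a balanced set $U\subseteq V^*$ with $|U|\le3kpn$ such that (A2) holds and, for every $x\in V^*$, the link of $x$ in $G$ has $pn/(64k^2)$ pairwise disjoint edges inside $U$.
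\end{claim}

\begin{proof}[Proof of Claim~\ref{pool}]
Put each vertex of $V^*$ in $U_0$ independently with probability $p$. At least half of the edges of $L_v$ lie in $V^*$, so $\mathbb E|L_v[U_0]|\ge p^{k-1}|L_v|/2$. One vertex changes $|L_v[U_0]|$ by at most $4k|L_v|/n$. By the bounded differences inequality, (A2) fails for $U_0$ and a given $v$ with probability $\exp(-\Omega(p^{2k-2}n))$.

Let $\nu_x$ be the largest number of disjoint edges of the link of $x$ inside $U_0$. To bound its mean, put $c_0=1/(8k^2)$, and mark each edge of the link independently with probability $q=c_0np^{2-k}/D\le1$. The expected number of marked edges inside $U_0$ is at least $c_0pn/2$. We count intersecting pairs of them according to whether they share one vertex or more. By (\ref{codeg}), the expected number of such pairs is at most
$$D\cdot\frac{k^2D}n\,q^2p^{2k-3}+D\cdot\frac{k^4D}{n^2}\,q^2p^{k-1}=\frac{c_0pn}8+o(pn).$$
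Deleting one edge from each pair shows that $\mathbb E\nu_x\ge c_0pn/4$. One vertex changes $\nu_x$ by at most $1$, so $\nu_x<c_0pn/8$ with probability $\exp(-\Omega(p^2n))$.

Hence some outcome has both properties and satisfies $|U_0\cap V_j|\le2pn$ for all $j$. Add vertices of $V^*$ until each $V_j$ contains exactly $\lceil2pn\rceil$ chosen vertices.
\end{proof}

Put $\ell=\lfloor\log^2n\rfloor$. The next claim describes all vertices, and all relations between them, with few generators.

\begin{claim}\label{basis}
There are a set $B\subseteq V^*$ with $|B|=O(\log n)$, a linear map $\pi:\mathbb Z^{V^*}\to\mathbb Z^B$, and a set $R\subseteq\{\pi(e):e\in G\}$ with $|R|\le\log^2n$, such that:
\begin{itemize}
\item[(a)] $\pi(u)\in\{0,\pm1\}^B$ and $u\sim_\ell\pi(u)$ for every $u\in V^*$;
\item[(b)] for every $e\in G$, $\pi(e)$ is a combination of $R$ with coefficients in $\{0,\pm1\}$.
\end{itemize}
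\end{claim}

\begin{proof}[Proof of Claim~\ref{basis}]
Let $B\subseteq V^*$ be maximal such that no nonzero $x\in\{0,\pm1\}^B$ has $x\sim_\ell0$. Put $\pi(u)=u$ for $u\in B$. For $u\notin B$, maximality provides $\pi(u)$ as in (a).

Suppose that $B$ has a subset $B'$ of size $b=\lceil K\log n\rceil$, where $K$ is a large constant. Fix $o_j\in V_j\cap V^*$ for each $j$. For every $S\subseteq B'$, choose integers $0\le a_j\le b$ such that $S+\sum_ja_jo_j$ is balanced, and let $y$ be the vector that Lemma~\ref{short} gives for it. There are at most $(b+1)^k(kn+1)^{2k^3}<2^b$ possibilities for $(a_1,\ldots,a_k,y)$. So two distinct subsets satisfy $S\sim_{O(b)}S'$, contrary to the choice of $B$. Thus $|B|=O(\log n)$.

Let $R$ be a maximal subset of $\{\pi(e):e\in G\}$ whose subset sums are all distinct. Then (b) holds by maximality. Also $2^{|R|}\le(2k|R|+1)^{|B|}$, so $|R|\le\log^2n$.
\end{proof}

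For $b\in B$, a {\it negative $b$-unit} is an edge of the link of $b$ in $G$. A {\it positive $b$-unit} is obtained by taking an edge $e\in G$ through $b$ and forming a disjoint union of $k-1$ sets, one from the link in $G$ of each vertex of $e\setminus\{b\}$. A negative $b$-unit $S$ satisfies $S\sim_1-b$, and a positive one satisfies $S\sim_kb$. By (\ref{codeg}), units of both signs can be found avoiding any $o(n)$ given vertices. A {\it copy} of $x\in\mathbb Z^B$ consists of $|x_b|$ $b$-units with the sign of $x_b$, for each $b\in B$.

Put $m_0=\lceil pn\log n\rceil$. We now choose units, all disjoint from each other and from $U$, and define some vertex sets called {\it tiles}.
\begin{itemize}
\item[(T1)] For each $u\in U$, choose a copy of $-\pi(u)$. Its units together with $u$ form a tile.
\item[(T2)] For each $\rho\in R$, choose $m_0$ copies of $\rho$ and $m_0$ copies of $-\rho$. The units of each copy form a tile.
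\item[(T3)] Add further units so that, for each $b\in B$, there are exactly $2^h$ $b$-units of each sign, where $2^h=O(pn\log^3n)$. Call all units chosen so far {\it outer}. For each $b$, take a digraph from Lemma~\ref{network}. Assign the positive outer $b$-units to its sources and the negative ones to its sinks. Give every other node a new positive and a new negative $b$-unit, and let these two form a tile. For each arc, the positive unit of its tail and the negative unit of its head also form a tile.
\end{itemize}
There are $O(pn\log^5n)$ units and tiles, and each vertex lies in at most three tiles. By Claim~\ref{basis}(a), $\rho\sim_{k\ell+1}0$ for every $\rho\in R$. It follows that every tile $Z$ satisfies $Z\sim_{O(\log^2n)}0$.

Apply Lemma~\ref{real} to the tiles one at a time, letting $F$ consist of $U$, all units, and the vertices of all matchings found earlier. We obtain matchings $M_Z^-$ and $M_Z^+$ with $O(\log^5n)$ edges each, and $|F|=O(pn\log^{10}n)$ throughout. Let $A$ be the union of all these matchings. Then $Q$ is the disjoint union of $U$, the units and the sets $V(M_Z^-)$, and (A1) holds.

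\begin{claim}\label{exact}
If $L\subseteq U$ and $L\sim_{m_0}0$, then $A$ contains a matching with vertex set $(Q\setminus U)\cup L$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{exact}]
By Claim~\ref{basis}(b), $\pi(L)=\sum_{\rho\in R}c_\rho\rho$ for integers $c_\rho$ with $|c_\rho|\le m_0$. Select the tiles in (T1) for $u\in L$. For each $\rho$, select $|c_\rho|$ tiles in (T2) that come from copies of $\mathrm{sgn}(c_\rho)\rho$. Since $-\pi(L)+\sum_\rho c_\rho\rho=0$, for each $b$ the selected tiles contain equally many positive and negative $b$-units.

So the remaining outer $b$-units correspond to equally many sources and sinks. Join these by node-disjoint paths, using Lemma~\ref{network}. Select the tiles of the arcs on the paths, and the tiles of all nodes off the paths that are neither sources nor sinks. The selected tiles now partition the union of $L$ and all units. Take $M_Z^+$ for the selected tiles and $M_Z^-$ for the others.
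\end{proof}

Taking $L=\emptyset$ shows that $Q\setminus U$ is balanced, and hence so is $Q$.

Finally we prove (A3), with $c=1/(200k^2)$. Let $W\subseteq U$ be balanced with $|W|\le cpn$. By Lemma~\ref{short}, $U\setminus W\sim_{O(pn)}y$ for a nonnegative $y$ of norm less than $2k^3$. Replacing each vertex of $y$ by an edge of its link in $G$ gives a nonnegative $y'$ of norm less than $2k^4$ with $y\sim_{O(1)}-y'$. For each vertex of $y'$, counted with multiplicity, choose an edge of its link inside $U\setminus W$, so that these edges are pairwise disjoint. Their union $Y$ has fewer than $2k^5$ vertices and satisfies $Y\sim_{O(1)}y$.

By Claim~\ref{pool}, such choices are possible as long as at most $2cpn$ vertices are excluded. So we can construct $\lfloor cpn/(2k^5)\rfloor$ pairwise disjoint sets $Y$ in this way. Each has $U\setminus(W\cup Y)\sim_{m_0}0$, and Claim~\ref{exact} gives a matching in $A$ with vertex set $Q\setminus(W\cup Y)$. Choosing one of these sets uniformly at random proves (A3).
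\end{proof}

\section{Covering lemma}
In this section we prove Lemma~\ref{covering}. We use the following special case of a theorem of Gould and Kelly, in which all codegree bounds are equal and the weight functions are indicators of sets.

\begin{lem}[Theorem 1.4 in \cite{GK}]\label{nibble}
For every $k\ge3$ and every sufficiently small $\beta>0$, there is $a_0$ such that the following holds for all sufficiently large $\Delta$ and all $B\ge1$. Let $\mathcal H$ be a $(k+1)$-graph on at most $\Delta^{\log\Delta}$ vertices, with all degrees $(1\pm1/B)\Delta$ and with $\Delta_2(\mathcal H)\le\Delta/B^k$. Let $\mathcal S$ be a family of at most $\Delta^{\log\Delta}$ vertex sets, each of size at least $B$. Then some matching of $\mathcal H$ misses at most $|S|B^{\beta-1}\log^{a_0}\Delta$ vertices of every $S\in\mathcal S$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{covering}]
Deleting $Q_j$ disturbs the degrees of $G$ by more than the pool $U_j$ can make up for. So we first restore exact regularity with weights, in the spirit of the boosting step in~\cite{GKLO}.

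\begin{claim}\label{boost}
There is a constant $C_1$ such that for every $j$ there is a function $w_j$ on $G$ with the following properties: $w_j(e)=0$ if $e$ meets $Q_j$, $w_j(e)=1\pm C_1\theta$ otherwise, and $\sum_{e\ni v}w_j(e)=d$ for all $v\notin Q_j$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{boost}]
Let $X=V\setminus Q_j$, and let $\mathcal E$ be the space of balanced vectors in $\mathbb R^X$ with the maximum norm. Since $X$ is balanced, $\mathbf1\in\mathcal E$. Write $\bar a$ for the mean of $a\in\mathcal E$, and define
$$(\Gamma a)(u)=\frac1d\sum_{v\in X}d_{G[X]}(uv)a(v),\qquad\Gamma_0a=a+(k-1)\bar a\mathbf1.$$
Both operators map $\mathcal E$ to itself. For $\Gamma$, this is because $\Gamma a$ is a linear combination of edges. We have $\Gamma_0^{-1}a=a-(1-1/k)\bar a\mathbf1$, so $\|\Gamma_0^{-1}\|\le2$.

For distinct $u,v$, the ratio $d_H(uv)/D$ is $(k-1)/(n-1)$ in the non-partite case. In the partite case it is $1/n$ across classes and $0$ within a class. In both cases,
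$$\frac1D\sum_{v\in X}d_H(uv)a(v)=(\Gamma_0a)(u)+O(\theta)\|a\|_\infty\qquad(a\in\mathcal E,\ u\in X).$$
At most $|Q_j|\Delta_2(G)\le3k\theta d$ edges of $G$ through $u$ meet $Q_j$. Since $G$ is $d$-smooth, it follows that $\|\Gamma-\Gamma_0\|\le1/10+O(\theta)\le1/4$. Therefore $\Gamma$ is invertible on $\mathcal E$, and $\|\Gamma^{-1}\|\le4$.

The vector $b(u)=1-d_{G[X]}(u)/d$ lies in $\mathcal E$ and has norm $O(\theta)$. Put $a=\Gamma^{-1}b$, and let $w_j(e)=1+\sum_{v\in e}a(v)$ for $e\in G[X]$. The weights at $u$ sum to $d_{G[X]}(u)+d\,b(u)=d$.
\end{proof}

Let $m=\lfloor(1-\theta)d/(1+C_1\theta)\rfloor$, and put $y_e=d^{-1}\sum_{j\le m}w_j(e)$ for $e\in G$. By (C2), an edge meets at most $k\theta d$ of the $Q_j$. Hence
$$1-O(\theta)\le y_e\le1-\theta.$$
Treat the edges $e\in G$ independently, as follows. With probability $y_e$, declare $e$ {\it active}. Otherwise declare it {\it reserved}, and give it to one of its $k$ vertices, chosen uniformly at random.

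Define a $(k+1)$-graph $\mathcal H$ whose vertices are the active edges and the pairs $(v,j)$ with $j\le m$ and $v\notin Q_j$. For each active $e$ and each $j\le m$, include the edge $\{e\}\cup\{(v,j):v\in e\}$ independently with probability $w_j(e)/(2y_e)$.

The degree of $(v,j)$ is a sum of independent indicators with mean $d/2$. The same is true for the degree of $e$, given that $e$ is active. By Chernoff's bound and (C3), we can fix an outcome such that:
\begin{itemize}
\item[(a)] all degrees of $\mathcal H$ are $(1\pm n^{-1/3})d/2$;
\item[(b)] every pair of vertices lies in $O(\theta d/n+\log^2n)$ reserved edges;
\item[(c)] for all $v$ and $j$, at least $n^{-(4k+2)\gamma}d/(2k)$ reserved edges given to $v$ lie in $U_j\cup\{v\}$.
\end{itemize}
Also $\Delta_2(\mathcal H)\le3kd/n$. Apply Lemma~\ref{nibble} with $\Delta=d/2$, $B=n^{1/(2k)}$ and a small $\beta\le\gamma$. We use three kinds of sets: the pairs $(v,j)$ with $j$ fixed, the pairs $(v,j)$ with $v$ fixed, and the active edges through two fixed vertices. Sets of size less than $B$ are first enlarged arbitrarily to size $\lceil B\rceil$. The resulting matching misses at most $(|S|/B+1)n^{\gamma/4}$ elements of each original set $S$.

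This matching corresponds to edge-disjoint matchings $M_j\subseteq G[V\setminus Q_j]$ of active edges. It leaves uncovered at most $\zeta n$ pairs $(v,j)$ for each $j$, and at most $\zeta d$ for each $v$. Every pair of vertices lies in $O(\theta d/n+n^{\gamma/4})$ unused active edges.

Take the uncovered pairs $(v,j)$ one at a time. Add to $M_j$ an unused reserved edge, given to $v$, which lies in $U_j\cup\{v\}$ and is disjoint from the current $M_j$. Among the edges in (c), at most $\zeta d$ have been used before, and at most $k\zeta n\cdot3kd/n$ meet $V(M_j)\cap U_j$. Since $\zeta=n^{-5k\gamma}=o(n^{-(4k+2)\gamma})$, a suitable edge always exists.

At the end, $V(M_j)=(V\setminus Q_j)\cup W_j$ with $W_j\subseteq U_j$ and $|W_j|\le k\zeta n$. Every vertex is covered by at least $m-\theta d$ of the matchings, so
$$\Delta(G')\le(1+\theta)d-m+\theta d=O(\theta d).$$
The bound on $\Delta_2(G')$ follows from (b) and the bound on unused active edges. This completes the proof.
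\end{proof}

\end{document}
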